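\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shX}{\mathcal{X}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The mirror of the threefold with Brauer group $(\ZZ/8\ZZ)^2$]
{The SYZ mirror of the Calabi-Yau threefold with Brauer group $(\ZZ/8\ZZ)^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The torsion in the cohomology of a Calabi-Yau threefold $X$ is determined
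by two finite groups, $H_1(X,\ZZ)$ and the Brauer group
$\Br(X)=H^3(X,\ZZ)_{tors}\cong H_2(X,\ZZ)_{tors}$. Batyrev and Kreuzer
\cite{BK} found that mirror symmetry exchanges them for hypersurfaces in
toric varieties. The threefold $V=V^1_{8,y}$ of Gross and Popescu \cite{GP}
has long been expected to behave differently. It has a free action of
$G=(\ZZ/8\ZZ)^2$, and Gross and Pavanelli \cite{GPav} proved that it is
simply connected with $\Br(V)\cong(\ZZ/8\ZZ)^2$. On the basis of a
conjectural torus fibration, they predicted that its
Strominger-Yau-Zaslow mirror \cite{SYZ} has fundamental group $\ZZ/8\ZZ$
and Brauer group $\ZZ/8\ZZ$, and suggested that this mirror is a quotient of
$V$ itself.

There is good evidence for the prediction. Bak \cite{Bak} and Schnell
\cite{Sch} showed that $V$ and $V/G$ are derived equivalent, and Addington
\cite{Add} drew the consequences for Brauer groups. Hosono and Takagi
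\cite{HT} confirmed the prediction on the level of periods: they found the
required large complex structure limits and computed the instanton
expansions there, leaving the SYZ picture for future work.

In this paper we prove the prediction in the SYZ form in which it was made.
We construct the torus fibration, over $S^3$, and show that the dual
fibration lives on the quotient of $V$ by $\ZZ/8\ZZ$, and that this quotient
has Brauer group $\ZZ/8\ZZ$. The fibrations are much more than topological.
On suitable members of the two families, all fibres, the singular ones
included, are Lagrangian for Ricci-flat metrics and are special up to an
exponentially small error, and in the limit the symplectic and complex affine
structures are interchanged. The same quotient is also mirror to $V/G$, this
time over a lens space. See Theorem \ref{main}.

The proof places $V$ in a class of threefolds which is closed under mirror
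symmetry. Each is built from a pair of lattices $(\Lambda,\Lambda')$ in the
Euclidean plane. Its fundamental group and Brauer group can be read off from
the lattices (Theorem \ref{torsion}), and its mirror is obtained by replacing
$\Lambda'$ with the dual lattice (Theorem \ref{syz}). The class also contains
a simply connected threefold with Brauer group $(\ZZ/7\ZZ)^2$.

Several ingredients come from earlier work. Hulek and Ranestad \cite{HR}
studied degenerate Calabi-Yau threefolds made of two elliptic scrolls meeting
in an abelian surface; see also \cite{Zah}. Our gluing is a six-dimensional
version of Kovalev's twisted connected sum \cite{Kov}, with the finite
quotients of \cite{CGN}. Hyperk\"ahler rotation was used to produce SYZ
fibrations by Gross and Wilson \cite{GW}, and on non-compact surfaces by
Collins, Jacob and Lin \cite{CJL}. Dual fibrations on the quintic and its
mirror were built topologically by Gross \cite{TMS} and symplectically by
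Casta\~no-Bernard and Matessi \cite{CBM}. The approach of Li \cite{Li} gives
exactly special Lagrangian fibrations on most of the volume, but this region
does not determine the torsion.

\section{The threefolds}

Let $x_j$, $j\in\ZZ/8\ZZ$, be coordinates on $\PP^7$, and let $\xi$ be a
primitive eighth root of unity. The substitutions $\sigma(x_j)=x_{j-1}$ and
$\tau(x_j)=\xi^{-j}x_j$ generate a subgroup $G\cong(\ZZ/8\ZZ)^2$ of $PGL_8$.
For $w\in\PP^2$ let $V_w\subseteq\PP^7$ be defined by the four quadrics
\[
g_j=w_0(x_j^2+x_{j+4}^2)+w_1(x_{j+1}x_{j+7}+x_{j+3}x_{j+5})
+w_2x_{j+2}x_{j+6},\qquad 0\le j\le 3,
\]
which are permuted by $\sigma$. The variety $V_{8,y}$ of \cite{GP} is $V_w$
for $w=(y_1y_3:-y_2^2:y_1^2+y_3^2)$. We need the following facts.

\begin{theorem}
\label{review}
For general $w$, the threefold $V_w$ has $64$ ordinary double points and no
other singularities. It has a small resolution $V=V^1_{8,y}$ of Picard number
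two, on which $G$ acts freely, and which is fibred over $\PP^1$ in abelian
surfaces. If $H$ is the hyperplane class, $F$ the class of a fibre and $e$ an
exceptional curve, then $H^3=H^2F=16$, $F^2=0$ and $F\cdot e=1$.
\end{theorem}

\begin{proof}
See \cite{GP}, \S 6, and \cite{GPav}, \S 1.
\end{proof}

\begin{lemma}
\label{ci}
$V_w$ is a complete intersection for every $w\in\PP^2$.
\end{lemma}

\begin{proof}
Put $p_j=x_j+x_{j+4}$, $q_j=x_j-x_{j+4}$, $c=2w_0+w_2$ and $d=2w_0-w_2$. For
$j=0,1$,
\[
4(g_j+g_{j+2})=\alpha_j+4w_1p_{j+1}p_{j+3},\qquad
4(g_j-g_{j+2})=\beta_j-4w_1q_{j+1}q_{j+3},
\]
where
\[
\alpha_j=c(p_j^2+p_{j+2}^2)+d(q_j^2+q_{j+2}^2),\qquad
\beta_j=d(p_j^2-p_{j+2}^2)+c(q_j^2-q_{j+2}^2).
\]
If $c=d=0$, the equations are four monomials in disjoint variables. If
$w_1=0$, they are four independent linear forms in the squares of the
variables. Both are regular sequences.

Otherwise, consider
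$\Phi=(p_0p_2,q_0q_2,\alpha_0,\beta_0):\CC^4\to\CC^4$. The cone over $V_w$ is
the fibre product of $\Phi$ with the composite of $\Phi$ and a linear
automorphism. The Jacobian of $\Phi$ is a non-zero multiple of
\[
c^2(p_0^2-p_2^2)(q_0^2+q_2^2)-d^2(p_0^2+p_2^2)(q_0^2-q_2^2),
\]
so $\Phi$ has finite fibres outside a subset of the target of dimension at
most two. Since $\alpha_0$ vanishes identically on none of the four planes
$p_0p_2=q_0q_2=0$, we have $\dim\Phi^{-1}(0)\le1$. By homogeneity, all fibres
have dimension at most one. The fibre product thus has dimension at most four.
\end{proof}

We now give a second construction. Let $W$ be a Euclidean plane, and let
$\ell_1,\ell_2$ be two lines through the origin which are neither equal nor
perpendicular. Call a lattice $\Lambda\subseteq W$ \emph{admissible} if
\[
(\Lambda\cap\ell_j)\oplus(\Lambda\cap\ell_j^\perp)
\text{ has index $3$ in $\Lambda$, for $j=1,2$.}
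\]
The dual lattice $\Lambda^*\subseteq W$ is obtained from $\Lambda$ by a
quarter turn and a rescaling, so it is admissible if $\Lambda$ is.

Given admissible lattices $\Lambda$ and $\Lambda'$, put
\[
A=(W\otimes\CC)/(\Lambda\oplus i\Lambda').
\]
The images $E_j,E_j'\subseteq A$ of $\ell_j\otimes\CC$ and
$\ell_j^\perp\otimes\CC$ are elliptic curves. Their intersection
$\Gamma_j\cong(\ZZ/3\ZZ)^2$ is the full $3$-torsion subgroup of each. Embed
$E_j$ as a plane cubic, and let $S_j$ be the blow-up of $\PP^2$ in its nine
flexes. This is the surface of the Hesse pencil. It has $E_j$ as a fibre, and
the action of $\Gamma_j$ extends to it. Set
\[
X_j=(S_j\times E_j')/\Gamma_j,
\]
where $\Gamma_j$ acts antidiagonally. This smooth threefold contains
$A=(E_j\times E_j')/\Gamma_j$ as an anticanonical divisor with trivial normal
bundle. We form the normal crossing variety
\[
X_0=X_0(\Lambda,\Lambda')=X_1\cup_AX_2.
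\]
Translation by a point of $E_j'$ extends from $A$ to $X_j$, and
$E_1'+E_2'=A$. Hence changing the gluing by a translation of $A$ does not
change $X_0$.

\begin{proposition}
\label{smoothing}
$X_0$ is the central fibre of a projective family $\shX$ over a disc, with
smooth total space and trivial relative canonical bundle, whose other fibres
$X_t$ are smooth and have $H^1(\O_{X_t})=H^2(\O_{X_t})=0$.
\end{proposition}

\begin{proof}
The four lines $\ell_j,\ell_j^\perp$ are rational for both lattices. They
determine the rational structure of $W$ and its inner product up to scale. So
a multiple of the inner product is integral on $\Lambda\times\Lambda'$, and
gives an ample line bundle $L$ on $A$ for which $E_j$ and $E_j'$ are
orthogonal. The degree of $L$ on $E_j$ is a multiple $3k_j$ of three, by
admissibility. After twisting by $\Pic^0A$ we may assume
$L|_{E_j}=\O_{\PP^2}(k_j)|_{E_j}$ for both $j$. The $\Gamma_j$-linearization
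of the pull-back of $L$ to $E_j\times E_j'$ extends uniquely to
$\O_{\PP^2}(k_j)\boxtimes L|_{E_j'}$ on $S_j\times E_j'$. This gives a line
bundle $H_j$ on $X_j$ extending $L$. The bundles $H_j(A)$ are ample and agree
on $A$, so $X_0$ is projective.

We have $H^1(\O_{X_1})\oplus H^1(\O_{X_2})\cong H^1(\O_A)$ and
$H^2(\O_{X_j})=0$, so $H^1(\O_{X_0})=H^2(\O_{X_0})=0$. The dualizing sheaf of
$X_0$ is trivial, as is $N_{A/X_1}\otimes N_{A/X_2}$. A projective normal
crossing variety with these last two properties has a smoothing with smooth
total space (\cite{FFR}, Theorem 1.1 and the discussion before it; see also
\cite{CLM}). The vanishing just noted passes to nearby fibres, and shows that
line bundles extend uniquely from $X_0$ to $\shX$.
\end{proof}

We call $X_t$, for small $t\ne0$, a Calabi-Yau threefold \emph{of type}
$(\Lambda,\Lambda')$.

Now let $\Lambda_8$ be the lattice with basis $a_1,a_2$ and Gram matrix
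\[
\begin{pmatrix}3&1\\1&3\end{pmatrix},
\]
and let $\ell_j=\RR a_j$. Then $\Lambda_8\cap\ell_1^\perp$ is generated by
$a_1-3a_2$, of norm $24$, and symmetrically for $\ell_2$. So $\Lambda_8$ is
admissible. The group $\Lambda_8^*/\Lambda_8$ is cyclic of order eight, and
for each $j$ it is generated by a vector in $\ell_j^\perp$. Also
$\Lambda_8^*\cap\ell_j=\ZZ a_j$. It follows that for any $\lambda>0$ the group
\[
G'=(\Lambda_8^*/\Lambda_8)\oplus i\lambda(\Lambda_8^*/\Lambda_8)
\]
acts freely on $X_0(\Lambda_8,\lambda\Lambda_8)$, by translations along the
$E_j'$, with quotient $X_0(\Lambda_8^*,\lambda\Lambda_8^*)$. We smooth the
quotient and extend the covering to the family. This gives a threefold $X_t$
of type $(\Lambda_8,\lambda\Lambda_8)$ with a free action of $G'$. Its
quotients by the two summands of $G'$ have types
$(\Lambda_8^*,\lambda\Lambda_8)$ and $(\Lambda_8,\lambda\Lambda_8^*)$.

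\begin{theorem}
\label{identify}
The pair $(X_t,G')$ is deformation equivalent to $(V,G)$. We may arrange that
either summand of $G'$ corresponds to $\langle\tau\rangle$.
\end{theorem}

\begin{proof}
Take $L$ to be the polarization given by the Gram matrix. It has type $(1,8)$
and kernel $G'$, and has degree $3$ on $E_j$ and $24$ on $E_j'$. The bundles
$H_j$ above glue, and extend to a bundle $H$ on $\shX$. Note that
$H_j^3=3\cdot24/9=8$.

For $k=1,2$, restriction $H^*(S_j,\O_{\PP^2}(k))\to H^*(E_j,\O_{\PP^2}(k))$
is an isomorphism. Hence
\begin{equation}
\label{acyclic}
H^*(X_j,kH_j-A)=0,\qquad H^*(X_0,kH)\cong H^*(X_j,kH_j)\cong H^*(A,L^k).
\end{equation}
So on $X_t$ the bundles $H$ and $2H$ have $8$ and $32$ sections, and no
higher cohomology. The push-forward of $H_j$ to the elliptic curve
$E_j'/\Gamma_j$ is semistable of slope $8/3$, since it pulls back to
$(L|_{E_j'})^{\oplus3}$. It is therefore globally generated, and so is $H_j$.
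We obtain a family of morphisms $\phi_t:X_t\to\PP^7$.

We claim that $\phi_t$ is birational onto its image. The basis $a_1,a_2$
identifies $A$ with the square of an elliptic curve. An elliptic curve in $A$
with projections $u,v$ has degree $2\deg u+2\deg v+\deg(u+v)\ge3$. By
Reider's theorem (\cite{BL}, \S10.4), $\phi_0$ therefore embeds $A$. The
threefold $Y_j=\phi_0(X_j)$ spans $\PP^7$, so its degree is at least five. As
this degree divides eight, $X_j\to Y_j$ is birational. Suppose $Y_1=Y_2$. The
resulting birational map between $X_1$ and $X_2$ preserves general Albanese
fibres, and these map to planes. Then a translate of $E_1$ and a translate of
$E_2$ are cubics in the same plane, which is impossible because
$E_1\cdot E_2=1$ on $A$. Thus $Y_1\ne Y_2$, and $\phi_0$ is a closed embedding
over a neighbourhood of a general point of $Y_1$. This persists for small $t$,
proving the claim. In particular $\phi_t(X_t)$ has degree $16$.

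The group $G'$ preserves $H$, with the same commutator pairing as for $L$.
This pairing is non-degenerate, so there are coordinates on $\PP^7$ in which
$G'=G$ and a chosen summand is $\langle\tau\rangle$. The elements $\sigma^4$
and $\tau$ commute on $2H$ and generate a group of order $16$. It acts freely
on $X_t$, so its invariants in $H^0(X_t,2H)$ have dimension $32/16=2$. Its
invariant quadrics are spanned by $x_0^2+x_4^2$, $x_1x_7+x_3x_5$ and $x_2x_6$.
Hence $g_0$ vanishes on $\phi_t(X_t)$ for some $w$, and so do all the $g_j$.
By Lemma \ref{ci} and a comparison of degrees, $\phi_t(X_t)=V_w$.

The same holds for the $G$-cover $X$ of any small deformation of $X_t/G$.
These deformations form a smooth germ of dimension $h^{1,2}=2$, by Theorem
\ref{torsion} below, whose proof is independent of this one. The parameter
$w$ is a holomorphic function on this germ. Members with the same $w$ are
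birational, so their holomorphic three-forms have the same group of periods up
to scale. By local Torelli, the fibres of $w$ are countable. We may therefore
choose $X$ so that $w$ is general.

Now $X\to V_w$ is a projective crepant resolution, hence small. By Theorem
\ref{review}, $X$ is either $V$ or the flop $V^+$ of all $64$ exceptional
curves. To exclude $V^+$, let $D$ be the line bundle which is $\O(A)$ on $X_1$
and trivial on $X_2$, and carry it along to $X$. Then $D^2=0$ and $H^2D=16$.
By \eqref{acyclic} and semicontinuity, $H^0(X,2H-D)=0$. On $V^+$ the cubic
form is
\[
(xH+yF)^3=16x^3+48x^2y-64y^3=16(x-y)(x+2y)^2.
\]
So if $X=V^+$, then $D=2H-F$ up to torsion, and there is no torsion in
$\Pic X$ by Theorem \ref{torsion}. But then $2H-D=F$ is effective. Thus $X=V$.
\end{proof}

\section{The Brauer groups}

For admissible lattices, define finite groups
\[
P(\Lambda)=\Lambda/\big((\Lambda\cap\ell_1)+(\Lambda\cap\ell_2)\big),\qquad
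Q(\Lambda,\Lambda')=\big((\Lambda\otimes\Lambda')/(R_1+R_2)\big)_{tors},
\]
where
$R_j=(\Lambda\otimes\Lambda')\cap
(\ell_j\otimes\ell_j^\perp+\ell_j^\perp\otimes\ell_j)$.
The $R_j$ span distinct planes in the kernel of the inner product
$W\otimes W\to\RR$, so $R_1+R_2$ has rank three.

\begin{theorem}
\label{torsion}
If $X$ has type $(\Lambda,\Lambda')$, then $h^{1,1}(X)=h^{1,2}(X)=2$ and
\[
\pi_1(X)\cong P(\Lambda)\oplus P(\Lambda'),\qquad
\Br(X)\cong P(\Lambda^*)\oplus P(\Lambda'^*)\oplus Q(\Lambda,\Lambda').
\]
\end{theorem}

\begin{proof}
Put $M_j=X_j\setminus A$. Up to homotopy, $X$ is the union of $M_1$ and $M_2$
along $N=A\times S^1$, where the product structure comes from the holomorphic
trivializations of the normal bundles (compare Lemma \ref{compare}). Write $s$
for the class of $S^1$. The space $M_j$ is a bundle over $A/E_j$ with simply
connected fibre $S_j\setminus E_j$. By Van Kampen's theorem,
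$\pi_1(X)=H_1(A)/(H_1(E_1)+H_1(E_2))$, which is the first formula. We also see
that $\chi(X)=0$.

We next show that $H_2(M_j)$ is free of rank four and that $H_2(N)$ surjects
onto it. Consider the Gysin sequence
\[
H_3(X_j)\to H_1(A)\xrightarrow{\ \wedge s\ }H_2(M_j)\to H_2(X_j)
\xrightarrow{\ \cdot A\ }\ZZ.
\]
Rationally, the image of the first map is $H_1(E_j',\QQ)$. Products of a
section of $S_j$ with loops in $E_j'$ show that the image contains the
saturated subgroup $H_1(E_j')$. So it equals $H_1(E_j')$.

The threefold $X_j$ is the blow-up of a $\PP^2$-bundle over $A/E_j$ along a
connected curve. Hence $H_2(X_j)$ has a basis consisting of a line $h$, an
exceptional line $e$, and any class $\gamma$ from $H_2(A)$ of degree one over
$A/E_j$. The classes of degree zero on $A$ are generated by $\gamma$ and
$h-3e=\frac13[E_j]$. Choose generators $a,b,a'$ of $\Lambda\cap\ell_j$,
$\Lambda\cap\ell_j^\perp$, $\Lambda'\cap\ell_j$ with $(a+b)/3\in\Lambda$.
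Since $b\wedge ia'$ is rationally trivial in $X_j$, the integral class
$\frac13(a+b)\wedge ia'\in H_2(A)$ maps to $\pm(h-3e)$. This proves both
assertions.

The kernel $K_j$ of $H_2(N)\to H_2(M_j)$ is thus saturated of rank six. It
contains $(H_1(E_j)\oplus\ZZ s)\wedge H_1(E_j')$, because $S_j\setminus E_j$
is simply connected. Therefore
\[
K_j=\textstyle\bigwedge^2\Lambda\oplus\bigwedge^2\Lambda'\oplus R_j
\oplus\big(H_1(E_j')\wedge s\big).
\]
The Mayer-Vietoris sequence gives
\[
0\to\frac{\Lambda\otimes\Lambda'}{R_1+R_2}\oplus
\frac{H_1(A)}{H_1(E_1')+H_1(E_2')}\to H_2(X)\to\ZZ s\to0.
\]
So $b_2(X)=2$, which with $\chi(X)=0$ gives the Hodge numbers. A quarter turn
identifies the second summand with $P(\Lambda^*)\oplus P(\Lambda'^*)$.
\end{proof}

For $n\in\{1,2,4,5,7,8\}$ put $k=9-n$. Let $\Lambda_n$ be the lattice with
basis $a_1,a_2$ and Gram matrix
$\left(\begin{smallmatrix}3k&k\\k&3\end{smallmatrix}\right)$, and let
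$\ell_j=\RR a_j$. For $n=8$ this is the lattice used above.

\begin{corollary}
\label{examples}
The lattice $\Lambda_n$ is admissible, and for any $\lambda>0$ the groups are
as follows.
\[
\begin{array}{c|c|c}
\text{type}&\pi_1&\Br\\ \hline
(\Lambda_n,\lambda\Lambda_n)&0&(\ZZ/n\ZZ)^2\\
(\Lambda_n,\lambda\Lambda_n^*)\text{ or }(\Lambda_n^*,\lambda\Lambda_n)
&\ZZ/n\ZZ&\ZZ/n\ZZ\\
(\Lambda_n^*,\lambda\Lambda_n^*)&(\ZZ/n\ZZ)^2&0
\end{array}
\]
\end{corollary}

\begin{proof}
The primitive vectors on $\ell_1^\perp$ and $\ell_2^\perp$ are $a_1-3a_2$ and
$ka_2-3a_1$. So $\Lambda_n$ is admissible, $P(\Lambda_n)=0$ and
$P(\Lambda_n^*)\cong\ZZ/n\ZZ$. It remains to see that $Q$ vanishes.

In $\Lambda_n\otimes\Lambda_n$, write $a_{jl}=a_j\otimes a_l$. Then $R_1+R_2$
contains $a_{12}-a_{21}$, $a_{11}-3a_{12}$ and $ka_{22}-3a_{21}$, which span a
saturated subgroup of rank three. A quarter turn gives the same result for
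$\Lambda_n^*\otimes\Lambda_n^*$. In $\Lambda_n\otimes\Lambda_n^*$ we have
$a_1\otimes a_2^*\in R_1$ and $a_2\otimes a_1^*\in R_2$. Moreover $R_1$
contains
\[
\tfrac13\big((a_1-3a_2)\otimes(3a_1^*+a_2^*)-a_1\otimes a_2^*\big)
=a_1\otimes a_1^*-a_2\otimes a_2^*-3a_2\otimes a_1^*.
\]
So $R_1+R_2$ is the kernel of the trace, which is saturated.
\end{proof}

For $n=8$, the first row recovers the groups computed in \cite{GPav}.

\section{The torus fibrations}

By a \emph{torus fibration} we mean a smooth proper map $f:X\to B$ to a
three-manifold, together with a section, of the following kind. Outside a link
$\Delta\subseteq B$ it is a $T^3$-bundle. Near a point of $\Delta$ it is the
product of a $T^2$-fibration over a disc, having one fibre of type $I_1$, with
a trivial circle bundle over an interval. Two torus fibrations with the same
$B$ and $\Delta$ are \emph{dual} if the local systems $H_1(X_b,\ZZ)$ and
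$H_1(\check X_b,\ZZ)$ on $B\setminus\Delta$ are dual, as in \cite{TMS}.

Suppose the fibres are special Lagrangian for a K\"ahler form $\omega$ and a
holomorphic volume form $\Omega$, so that $\omega$ and $\Im\Omega$ vanish on
them. The \emph{symplectic} and \emph{complex affine structures} \cite{Hit}
are given by the maps which send $v\in T_bB$ to
\[
[\iota_v\omega]\in H^1(X_b,\RR),\qquad
[\iota_v\Im\Omega]\Big/\int_{X_b}\Omega\ \in\ H^2(X_b,\RR)\cong H_1(X_b,\RR).
\]
Dual fibrations \emph{interchange} the affine structures if the first map for
either one equals the second map for the other, up to an overall sign.

We start in real dimension four. A tensor on a half-cylinder with length
coordinate $r$ \emph{decays} if it is $O(e^{-\delta r})$ with all its
derivatives, for some $\delta>0$. Fix $\alpha,\beta,c>0$. Let
$E=\CC/(\alpha\ZZ+i\beta\ZZ)$, with coordinate $\zeta=x+iy$, let
$\Gamma=E[3]$, and let $u=r+is\in\CC/ic\ZZ$.

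Consider the rational elliptic surface $\pi:Z\to\PP^1$ with base coordinate
$v$ and Weierstrass equation
\[
\mathsf y^2+\mu v\,\mathsf x\mathsf y+(v^3+1)\mathsf y=\mathsf x^3.
\]
The section $(0,0)$ has order three; write $\theta$ for translation by it.
Choose $\mu$ so that the fibre at infinity is
$Z_\infty=\CC/(\beta\ZZ+ic\ZZ)$, with $\theta$ acting as translation by
$\beta/3$. We have $\mu^3\ne27$, and $\mu\ne0$ because a rectangular curve has
non-zero $j$-invariant. The discriminant is $(v^3+1)^3((\mu^3-27)v^3-27)$. So
there are three fibres of type $I_1$ and three of type $I_3$, and $\theta$
permutes the components of each $I_3$. With $\epsilon=e^{2\pi i/3}$, the
automorphism
$\rho(v,\mathsf x,\mathsf y)=(\epsilon v,\epsilon^2\mathsf x,\mathsf y)$
commutes with $\theta$, preserves the zero section, and fixes $Z_\infty$
pointwise.

Let $M=Z\setminus Z_\infty$, which is simply connected. On its end put
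$v=e^{2\pi(r+ix)/\alpha}$, and identify each fibre real-linearly with
$Z_\infty$, on which we use the coordinate $y+is$. This identifies the end
with that of $(\CC/ic\ZZ)\times E$, and $\langle\rho,\theta\rangle$ with
$\Gamma$. We call this the \emph{fibred chart}.

\begin{lemma}
\label{block}
$M$ has a second complex structure, with a $\Gamma$-invariant Ricci-flat
K\"ahler form $\omega_M$ and holomorphic volume form $\Omega_M$, such that:
\begin{enumerate}
\item $\omega_M$ and $\Im\Omega_M$ vanish on the fibres and on the zero
section of $\pi$.
\item In the fibred chart, $\Omega_M-du\wedge d\zeta$ decays, and
\[
\omega_M=dr\wedge ds+dx\wedge dy+d(m_1\,dy+m_2\,ds)
\]
for decaying $\rho$-invariant functions $m_1,m_2$ of $(r,x)$.
\item $M$ is equivariantly biholomorphic to $S\setminus E$, where $S$ is the
Hesse surface. There is an equivariant smooth tubular neighbourhood $(p,z)$ of
$E$ in $S$, with $p$ a retraction to $E$ and $z$ holomorphic, such that
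$(p,-\frac c{2\pi}\log z)$ differs from $(\zeta,u)$ by decaying terms.
\end{enumerate}
\end{lemma}

\begin{proof}
The two-form $\eta$ on $Z$ with a simple pole along $Z_\infty$ is
$\Gamma$-invariant. We normalize it so that in the fibred chart
\[
\eta=(dr+i\,dx)\wedge(\varpi_1\,dy+\varpi_2\,ds),
\]
where $\varpi_1,\varpi_2$ are holomorphic in $v^{-1}$ with values $1,i$ at
infinity. We use Theorems D and E of \cite{HHN}. They say that the complement
of a smooth anticanonical divisor with trivial normal bundle in a compact
K\"ahler manifold has, in the restriction of any K\"ahler class, a Ricci-flat
metric with the prescribed volume form which is exponentially asymptotic to a
product cylinder, and that this metric is determined by its class, volume form
and asymptotics. Take a $\Gamma$-invariant class of degree $\beta c$ on
$Z_\infty$. We obtain a $\Gamma$-invariant K\"ahler form $\kappa$ with
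$2\kappa^2=\eta\wedge\bar\eta$, such that $\kappa-dr\wedge dx-dy\wedge ds$
decays. Its hyperk\"ahler rotation
\[
\omega_M=\Im\eta,\qquad \Omega_M=\kappa+i\Re\eta
\]
satisfies (1) and (2).

Part (3) is a case of the compactification theorems of \cite{HHN} and
\cite{CC}. We give the argument, since we need the estimate. The integral of
$\Omega_M$ over a torus $\{u=u_0\}$ is independent of $u_0$, so it vanishes by
(2). A graph $\{u=u_0+\varphi(\zeta)\}$ is a holomorphic curve exactly when
$\Omega_M$ vanishes on it. In the flat limit, the linearization of this
equation is $\varphi\mapsto\bar\partial\varphi\wedge d\zeta$. This is an
isomorphism from functions of mean zero to two-forms of integral zero. The
implicit function theorem gives a unique small solution of mean zero for each
$u_0$ with large real part, and these solutions decay.

Thus the end is fibred by $\Gamma$-invariant elliptic curves. The complex
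structure of the base differs from the standard one by a decaying term. Passing
to isothermal coordinates, we may alter $u$ by a decaying term so that it
becomes holomorphic. Put $z=e^{-2\pi u/c}$. The periods of $\Omega_M/du$ on
the fibres are holomorphic in $z$ and tend to $\alpha$ and $i\beta$, so they
extend over $z=0$. The section $\zeta=0$ is holomorphic up to a decaying
error, which we remove by a decaying solution of the $\bar\partial$-equation
on the half-cylinder. The end is now the quotient of
$\{0<|z|\ll1\}\times\CC$ by the periods. We add the fibre $E$ over $z=0$, and
define $p$ by real-linear identification of the fibres.

The resulting compact surface $S$ is simply connected, $K_S=-E$, and $E$ moves
in a pencil. So $S$ is a relatively minimal rational elliptic surface, and
$\Gamma$ acts on its fibres by translations. It is therefore pulled back from
the universal curve with level three structure, which is the Hesse pencil. As
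$\chi(S)=12$, the map of bases has degree one.
\end{proof}

Now fix admissible lattices $\Lambda,\Lambda'$ and a number $c>0$. Choose
orthonormal frames of $W$ along $(\ell_j,\ell_j^\perp)$, with opposite
orientations for $j=1,2$. They give complex coordinates $\zeta_j$ and
$\zeta_j'=x_j'+iy_j'$ on $W\otimes\CC$. Apply Lemma \ref{block} with $E=E_j$.
Then $M_j=(M\times E_j')/\Gamma_j$ is $X_j\setminus A$, up to a translation of
$A$, which we have seen to be harmless. It carries the Ricci-flat structure
\[
\omega_j=\omega_M+dx_j'\wedge dy_j',\qquad
\Omega_j=i\,\Omega_M\wedge d\zeta_j'.
\]
The element $\rho$ translates $x_j'$ and $\theta$ translates $y_j'$. So
$(\pi,x_j')$ descends to a map
\[
f_j:M_j\to B_j=
\big(\CC\times\ell_j^\perp/(\Lambda\cap\ell_j^\perp)\big)/\langle\rho\rangle
\]
to an open solid torus. Its fibres are special Lagrangian, since
\begin{equation}
\label{forms}
\omega_j=\Im\eta+dx_j'\wedge dy_j',\qquad
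\Im\Omega_j=\kappa\wedge dx_j'-\Re\eta\wedge dy_j'.
\end{equation}
The zero section of $\pi$ and the condition $y_j'=0$ give a Lagrangian
section.

The map $f_j$ is a torus fibration whose discriminant consists of two circles.
Indeed, its fibres are $(Z_v\times S^1)/\langle\theta\rangle$. Near a fibre of
type $I_3$, the element $\theta$ acts freely on $Z$, the quotient has a fibre
of type $I_1$, and a flat circle bundle over this quotient is trivial. Near a
fibre of type $I_1$, the element $\theta$ lies in a fibre-preserving circle
action, which we can use to untwist the quotient.

We make the same construction for $(\Lambda,\Lambda'^*)$, with $1/c$ in place
of $c$, and mark its ingredients with a check. The bases $B_j$ do not change.
On the ends, $f_j$ and $\check f_j$ are trivial bundles whose fibres have
lattices $c\ZZ\oplus\Lambda'$ and $c^{-1}\ZZ\oplus\Lambda'^*$. These are dual
under the Euclidean pairing on $\RR\oplus W$.

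\begin{lemma}
\label{dual}
The Euclidean pairing extends to a duality between $f_j$ and $\check f_j$ over
all of $B_j$, which interchanges the affine structures.
\end{lemma}

\begin{proof}
The quotient of $Z$ by $\theta$ has Weierstrass equation
\[
\mathsf y^2+\mu v\,\mathsf x\mathsf y+(\mu^3v^3/27-v^3-1)\mathsf y
=\mathsf x^3.
\]
After rescaling the coordinates this is of the same form as $Z$, and its
section of order three generates the kernel of the dual isogeny. At infinity,
multiplication by $3i/\beta c$ carries the lattice $\frac\beta3\ZZ+ic\ZZ$ to
$\frac3\beta\ZZ+\frac ic\ZZ$, and the generator $ic/3$ of that kernel to
$-1/\beta$. Now $3/\beta$ is the length of a generator of
$\Lambda'^*\cap\ell_j$. So we may take this quotient, with the same coordinate
$v$ on the base, as $\check Z$. The isogeny $\psi:Z_v\to\check Z_v$ commutes
with $\rho$, and
\begin{equation}
\label{isogeny}
\psi^*\check\eta=\frac{3i}{\beta c}\,\eta.
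\end{equation}
In particular the two discriminants agree.

The first real homology of a smooth fibre of $f_j$ is
$H_1(Z_v,\RR)\oplus\ell_j^\perp$, and similarly for $\check f_j$. Pair the
second summands by the inner product, and the first summands by a constant
multiple of the intersection number $\psi_*\gamma\cdot\check\gamma$. This
pairing is locally constant and $\rho$-invariant. At infinity $\psi$ is a
quarter turn followed by a rescaling, so for the right constant we recover the
Euclidean pairing on the end. The pairing is then integral and unimodular at
one point of the connected space $B_j\setminus\Delta$, and hence at every
point.

By \eqref{forms}, the maps defining the affine structures respect the
splitting $\CC\oplus\ell_j^\perp$ of $T_bB_j$. On $\ell_j^\perp$ they are
constant. On $\CC$, by \eqref{forms} and \eqref{isogeny}, the complex one for
$f_j$ and the symplectic one for $\check f_j$ are both constant multiples of
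contraction with $\Re\eta$. The other two are constant multiples of
contraction with $\Im\eta$. So it suffices to compare them as $r\to\infty$,
where we have dual flat tori and the statement is immediate.
\end{proof}

We now glue. For large $T$, join the subsets $U_j=\{r_j\le T+1\}$ of $M_j$ by
$u_1+u_2=2T$ and the identity of $A$, using the fibred charts. Call the result
$X^T$. By our choice of orientations, the gluing matches the flat limits of
$(\omega_j,\Omega_j)$. It matches the fibrations and their sections exactly,
so we obtain a torus fibration $f^0:X^T\to B$. The base $B$ is the union of
two solid tori along $W/\Lambda$, with meridians on $\ell_1$ and $\ell_2$. It
is a lens space with fundamental group $P(\Lambda)$.

Cut off the functions $m_1,m_2$ of Lemma \ref{block} between $r_j=T-2$ and
$r_j=T-1$. This gives a symplectic form $\omega^0$ on $X^T$ for which the
fibres and the section are Lagrangian. Interpolating in the same way between
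$\Omega_j$ and its flat limit gives a three-form $\Omega^0$, whose imaginary
part vanishes on the fibres. The similarly glued Riemannian metrics have
uniformly bounded geometry, and diameter and volume $O(T)$. Call a family of
tensors \emph{negligible} if, for some $\delta>0$, each of its $C^k$ norms is
$O(e^{-\delta T})$.

\begin{lemma}
\label{compare}
Let $\shX$ be any smoothing of $X_0(\Lambda,\Lambda')$ as in Proposition
\ref{smoothing}. After rescaling its parameter, the fibre over
$t=e^{-4\pi T/c}$ can be identified with $X^T$ so that it has a holomorphic
volume form $\Omega$ with $\Omega-\Omega^0$ negligible.
\end{lemma}

\begin{proof}
Lemma \ref{block}(3) gives tubular neighbourhoods $(p,z_j)$ of $A$ in $X_j$.
Both $t$ and $z_1z_2$ trivialize $N_{A/X_1}\otimes N_{A/X_2}$ holomorphically,
so we may rescale $t$ to make these trivializations agree. By a partition of
unity, the two charts then extend to smooth coordinates $(p,z_1,z_2)$ near $A$
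in $\shX$ with $t=z_1z_2$. We can do this so that each $z_j$ is locally a
nowhere zero smooth function times a holomorphic equation for the other
component. Near $A$, identify the part $|z_1|\ge e^{-2\pi(T+1)/c}$ of $X_t$
with a subset of $X_1$ by forgetting $z_2$. Extend this by a smooth
trivialization of $\shX$ along the rest of $X_1$. Do the same for $X_2$.

Choose a relative holomorphic volume form $\Omega$ which restricts to
$\Omega_1$ and $\Omega_2$ on the central fibre. Near $A$, express its
restriction to $X_t$ in terms of $d\log z_1$, $d\log\bar z_1$ and the
translation-invariant forms on $A$. The coefficients are smooth functions of
$(p,z_1,z_2)$. They differ from their values at $z_2=0$ by $O(|z_2|)$. This
estimate is preserved by derivatives along $A$, by
$z_1\partial_{z_1}-z_2\partial_{z_2}$, and by its conjugate. On the part in
question $|z_2|=O(t^{1/2})$, and away from $A$ the difference is $O(t)$. So
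$\Omega-\Omega_1$ is negligible there, and likewise for $\Omega_2$.

We have described $X_t$ by gluing in the tubular charts, and $X^T$ by gluing
in the fibred charts. Near $r_j=T$ these charts differ negligibly, by Lemma
\ref{block}(3). Interpolating between them gives the identification.
\end{proof}

\begin{lemma}
\label{metric}
For large $T$, the complex manifold $(X^T,\Omega)$ has a Ricci-flat K\"ahler
form $\omega=\omega^0+d\nu$ with $\nu$ negligible.
\end{lemma}

\begin{proof}
Use the Hermitian metric given by the $(1,1)$-part of $\omega^0$. On $U_j$,
the metric and complex structure differ negligibly from those of $M_j$. Below,
$C$ and $m$ denote constants independent of $T$. By bounded geometry and the
bound on the volume, the Poincar\'e constant for functions is at most $CT^m$.
We claim that
\begin{equation}
\label{gap}
\|\gamma\|_{L^2}\le CT^m\|\nabla\gamma\|_{L^2}
\end{equation}
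for every $(0,2)$-form $\gamma$.

The metric on $M$ is real-analytic and is not flat, as $\chi(M)=12$. Its
holonomy lies in $SU(2)$, so it has no non-zero local parallel one-form. Hence
on a fixed connected compact domain in $M_j$, the only parallel $(0,2)$-forms
are the multiples of $\gamma_j=\bar\Omega_M$. By Rellich's lemma, on this
domain $\gamma$ lies within $C\|\nabla\gamma\|$ of some multiple
$c_j\gamma_j$. The form $\gamma_j$ is parallel on all of $M_j$, so Kato's
inequality and the Poincar\'e inequality for $|\gamma-c_j\gamma_j|$ give
\[
\|\gamma-c_j\gamma_j\|_{L^2(U_j)}\le CT^m\|\nabla\gamma\|_{L^2},
\]
up to a negligible multiple of $\|\gamma\|_{L^2}$. On $U_1\cap U_2$, the form
$\gamma_j$ is close to $d\bar u_j\wedge d\bar\zeta_j$. These two forms are
independent because $\ell_1\ne\ell_2$. So $c_1$ and $c_2$ satisfy the same
bound, and \eqref{gap} follows.

On a Ricci-flat K\"ahler manifold, the $\bar\partial$-Laplacian $\Box$ on
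$(0,2)$-forms is $\frac12\nabla^*\nabla$. On $X^T$ this holds up to an
operator with negligible coefficients. By \eqref{gap} and local elliptic
estimates, $\Box$ is invertible, and its inverse has polynomially bounded norm
on each H\"older space. The $(0,2)$-part $\gamma$ of $\omega^0$ is negligible
and $\bar\partial$-closed. So $\nu_1=\bar\partial^*\Box^{-1}\gamma$ is
negligible and $\bar\partial\nu_1=\gamma$. Thus
$\omega'=\omega^0-d(\nu_1+\bar\nu_1)$ is a K\"ahler form.

The constant multiple of $i\Omega\wedge\bar\Omega$ with the same integral as
$\omega'^3$ is $e^h\omega'^3$, where $h$ is negligible. We must solve
$(\omega'+i\partial\bar\partial\varphi)^3=e^h\omega'^3$. On functions of mean
zero, the linearization has an inverse of polynomially bounded norm, and the
remaining terms are uniformly quadratic. The contraction principle gives a
negligible solution $\varphi$. Take
$\omega=\omega'+i\partial\bar\partial\varphi$.
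\end{proof}

\begin{theorem}
\label{syz}
Let $\Lambda,\Lambda'$ be admissible, and choose smoothings of
$X_0(\Lambda,\Lambda')$ and $X_0(\Lambda,\Lambda'^*)$ as in Proposition
\ref{smoothing}. There are $C,\delta>0$ such that for every large $T$ these
smoothings have fibres $X$ and $\check X$, with Ricci-flat K\"ahler forms
$\omega,\check\omega$ and holomorphic volume forms $\Omega,\check\Omega$ of
the standard norm, for which the following hold.
\begin{enumerate}
\item There are dual torus fibrations $f:X\to B$ and $\check f:\check X\to B$.
The base is a lens space with fundamental group $P(\Lambda)$, and the
discriminant consists of four circles.
\item All fibres, and the two sections, are Lagrangian.
\item On the smooth part of every fibre of $f$, the restriction of $\Im\Omega$
has pointwise norm at most $Ce^{-\delta T}$. The same holds for $\check f$.
\item Over each of the two halves of $B$, the data differ negligibly from a
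pair of dual special Lagrangian fibrations of complete Ricci-flat manifolds
which interchange the symplectic and complex affine structures.
\end{enumerate}
\end{theorem}

\begin{proof}
The dualities of Lemma \ref{dual} for $j=1,2$ agree on the overlap, where both
are the Euclidean pairing. So $f^0$ and $\check f^0$ are dual. Identify $X$
with $X^T$ by Lemma \ref{compare}, and take $\omega$ from Lemma \ref{metric}.
Normalizing $\Omega$ changes it negligibly. Moser's argument, applied to the
segment from $\omega^0$ to $\omega^0+d\nu$, gives a diffeomorphism $\Psi$ with
$\Psi^*\omega=\omega^0$. It is the flow of a negligible vector field. Put
$f=f^0\circ\Psi^{-1}$, and define $\check f$ in the same way. Then (1) and (2)
hold. Since $\Psi^*\Omega-\Omega^0$ is negligible and $\Im\Omega^0$ vanishes
on the fibres of $f^0$, we get (3). The fibrations in (4) are $f_j$ and
$\check f_j$.
\end{proof}

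Let us say that two Calabi-Yau threefolds are \emph{SYZ mirror over $B$} if
their deformation families contain pairs $X,\check X$ satisfying (1)--(4) for
all large $T$.

\begin{theorem}
\label{main}
The threefolds $V$ and $V/\langle\tau\rangle$ are SYZ mirror over $S^3$, and
\[
\pi_1(V/\langle\tau\rangle)\cong\Br(V/\langle\tau\rangle)\cong\ZZ/8\ZZ.
\]
The threefolds $V/\langle\tau\rangle$ and $V/G$ are SYZ mirror over a lens
space with fundamental group $\ZZ/8\ZZ$.
\end{theorem}

\begin{proof}
Use the smoothings of Theorem \ref{identify} and their quotients. Theorem
\ref{syz} pairs the type $(\Lambda_8,\lambda\Lambda_8)$ with
$(\Lambda_8,\lambda^{-1}\Lambda_8^*)$, and the type
$(\Lambda_8^*,\lambda\Lambda_8)$ with
$(\Lambda_8^*,\lambda^{-1}\Lambda_8^*)$. By Theorem \ref{identify}, these four
threefolds are deformations of $V$, $V/\langle\tau\rangle$,
$V/\langle\tau\rangle$ and $V/G$. The two bases have fundamental groups
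$P(\Lambda_8)=0$ and $P(\Lambda_8^*)\cong\ZZ/8\ZZ$. Corollary \ref{examples}
gives the remaining assertion.
\end{proof}

\begin{remark}
Thus SYZ duality need not exchange $H_1$ and $\Br$. In Theorem \ref{torsion}
it exchanges the summands $P(\Lambda')$ and $P(\Lambda'^*)$, which come from
the fibre, and leaves in place $P(\Lambda)$ and $P(\Lambda^*)$, which come
from the base. That $V$ and $V/G$ share a mirror agrees with their derived
equivalence. We have not proved homological mirror symmetry for these pairs.
Nor do we claim that the error in Theorem \ref{syz}(3) can be removed while
keeping $f$ smooth: Joyce \cite{Joy} has argued that the discriminant of a
generic special Lagrangian fibration should have codimension one.
\end{remark}

\end{document}
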